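# De Giorgi's conjecture for the half-Laplacian up to dimension eight

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that stable solutions of $(-\Delta)^{1/2}u=u-u^3$, $|u|\le1$, are one-dimensional in $\mathbb R^n$ for $n\le7$, and that monotone solutions are one-dimensional for $n\le 8$. No minimality, energy growth or limit at infinity is assumed. We also improve the known energy estimates for stable solutions in every dimension and for every nonlinearity.

## 0. Introduction

We study bounded solutions of
$$(-\Delta)^{1/2}u=f(u)\quad\text{in }\mathbb R^n.\tag{0.1}$$
A solution is *stable* if $\int\xi(-\Delta)^{1/2}\xi\ge\int f'(u)\xi^2$ for all test functions $\xi$. Minimizers and monotone solutions are stable.

We call $f\in C^2([-1,1])$ *bistable* if
$$f(\pm1)=0,\qquad tf(t)>0\ \text{ for }0<|t|<1,\qquad f'(\pm1)<0<f'(0),\qquad \textstyle\int_{-1}^1f=0 .$$
Examples are $u-u^3$ and $\sin\pi u$. Put $W(t)=\int_t^1f$. For such $f$ there is a unique increasing solution $g$ on $\mathbb R$ with $g(0)=0$ and $g(\pm\infty)=\pm1$. It satisfies $1-|g|\asymp(1+|t|)^{-1}$ and $g'\asymp(1+t^2)^{-1}$, and the *layers* $g(e\cdot x-b)$, $|e|=1$, are minimizers [CS; Sa, §2].

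### Previous results

- Cabré and Solà-Morales [CS] classified stable solutions for $n=2$.
- Cabré and Cinti [CC] proved the sharp energy bound $CR^{n-1}\log R$ for minimizers. They proved that minimizers and monotone solutions are one-dimensional for $n=3$.
- Savin [Sa] proved this, for double-well potentials, for minimizers with $n\le7$. He also proved it for monotone solutions with $n\le8$, under the extra assumption that $u\to\pm1$ as $x_n\to\pm\infty$.
- Figalli and Serra [FS] classified stable solutions for $n=3$, and deduced De Giorgi's conjecture for (0.1) with $f=u-u^3$ for $n=4$. For stable solutions in any dimension they bounded the total variation by $CR^{n-1}\log R$ and the Sobolev energy by $CR^{n-1}\log^2R$.

To my knowledge, the cases $4\le n\le7$ (stable) and $5\le n\le8$ (monotone), both conjectured in [FS], have remained open. Recent preprints treat the classical Allen–Cahn equation ([CFFFS, LLW] for stable solutions in $\mathbb R^3$, [O] in $\mathbb R^7$) and nonlocal minimal surfaces of order close to one [DSTV]. Those results concern different equations and are not used here.

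### New results

**Theorem 1.** *Let $f$ be bistable and $n\le7$. Every stable solution $u:\mathbb R^n\to[-1,1]$ of (0.1) is $\pm1$ or a layer.*

**Theorem 2.** *Let $f$ be bistable and $n\le8$. Every solution $u:\mathbb R^n\to[-1,1]$ of (0.1) with $\partial_nu>0$ is a layer.*

In particular, all these solutions satisfy the sharp estimate of [CC], and their potential energy in $B_R$ is $O(R^{n-1})$.

**Theorem 3.** *Let $n\ge2$ and $f\in C^{1,\beta}$ be arbitrary. Let $u$ be a bounded stable solution with harmonic extension $v$. For $R\ge2$,*
$$\int_{B_R}|\nabla u|\le CR^{n-1}\log^{1/2}R,$$
$$\int_{B_R\times(0,R)}|\nabla v|^2+\iint_{B_R\times\mathbb R^n}\frac{|u(x)-u(y)|^2}{|x-y|^{n+1}}\le CR^{n-1}\log^{3/2}R,$$
*where $C$ depends only on $n$, $f$ and $\|u\|_\infty$.*

### Method

We approximate $\{u=0\}$, at its own regularity scale, by an almost minimal hypersurface. On it we consider the sum $k$ of the inverse radii of the largest tangent balls on the two sides. The two-point computation of Andrews [A] and Brendle [B], added over both sides, gives
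$$\Delta\log k\ge|\nabla\log k|^2-|A|^2-\text{errors}.$$
As in Schoen–Simon–Yau [SSY], we then test stability with a truncation of $k^p$, for $p$ slightly above $2$. The main error is the attraction between neighbouring sheets, of the type studied in [DPW, CDSV]. We compute it with its sharp constant and absorb it into the nonlocal part of the stability inequality.

A penalized reach is also combined with stability in [O]. Section 1 refines an idea of [CSV, FS], and Lemma 2.2 sharpens barrier estimates of [Sa].

We use standard elliptic theory and the uniform $C^{2,\alpha}$ bounds for bounded solutions [CS]. We also use the monotonicity, rectifiability, constancy and Allard regularity theorems for stationary varifolds [Si].

**Notation.** Put $d=n-1$ and $K(z)=|z|^{-n-1}$, and let $\omega$ be the volume of the unit ball of $\mathbb R^d$. Then $\int_{\{z_n=h\}}K=\omega/h^2$. Set
$$\mu=|\nabla u|\,dx,\quad \nu=\frac{\nabla u}{|\nabla u|},\quad a(x)=\int|\nu(x)-\nu(y)|^2K(x-y)\,d\mu(y),\quad \mathcal A=a\mu .$$
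In double integrals, a prime on a function denotes its value at $y$. Fix a smooth nonincreasing $\chi$ on $[0,\infty)$ that equals $1$ on $[0,\frac12]$ and is positive exactly on $[0,1)$. At a scale $\ell$ we write $L=\log\ell$.

## 1. Stability and the proof of Theorem 3

Let $\zeta$ be Lipschitz with compact support. Test stability with $\zeta|\nabla u|$, and subtract the equations for $\partial_iu$ tested with $\zeta^2\partial_iu$. This gives
$$\iint[(\zeta^2+\zeta'^2)\nu\cdot\nu'-2\zeta\zeta']K\,d\mu\,d\mu\ge0.$$
We use this in the two equivalent forms
$$\int\zeta^2d\mathcal A\le\iint(\zeta-\zeta')^2K\,d\mu\,d\mu,\tag{1.1}$$
$$\iint\zeta\zeta'|\nu-\nu'|^2K\,d\mu\,d\mu\le\iint(\zeta-\zeta')^2K\,\nabla u(x)\cdot\nabla u(y)\,dx\,dy.\tag{1.2}$$
For every bounded $\phi\ge0$ with compact support we also have
$$\Big(\int\phi\,d\mu\Big)^2=\Big|\int\phi\nabla u\Big|^2+\frac12\iint\phi\phi'|\nu-\nu'|^2d\mu\,d\mu.\tag{1.3}$$

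Fix $\ell\ge3$ and let $m=\sup_x\ell^{-d}\mu(B_\ell(x))<\infty$. In (1.2) take a standard cutoff between $B_{2\ell}$ and $B_{3\ell}$, and integrate by parts in $y$ on $\{|x-y|>1\}$. The $y$-integral is $O(\ell^{-2}L)$ for $|x|\le4\ell$, and $O(\ell^d|x|^{-n-1})$ otherwise. Hence
$$\iint_{B_{2\ell}\times B_{2\ell}}|\nu-\nu'|^2K\,d\mu\,d\mu\le CmL\,\ell^{d-2}.$$

Let $J$ be an interval and $0<s\le1$. Cover $B_\ell$ by a grid of cubes $Q$ of diameter $s\ell$, and apply (1.3) to $\phi=1_{Q\cap\{u\in J\}}$. Since $1_{\{u\in J\}}\nabla u$ is the gradient of a truncation of $u$, we have $|\int\phi\nabla u|\le C|J|(s\ell)^d$. Summing with Cauchy–Schwarz gives
$$\ell^{-d}\mu(B_\ell\cap\{u\in J\})\le C|J|/s+C(smL)^{1/2}.\tag{1.4}$$
Take $J$ to be the range of $u$ and $s=L^{-1/2}$, and take the supremum over centres. We obtain $m\le CL^{1/2}$. Consequently, for all balls of radius $\ell$,
$$\mu(B_\ell)\le C\ell^dL^{1/2},\qquad \mathcal A(B_\ell)\le C\ell^{d-2}L^{3/2}.\tag{1.5}$$

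It follows that, for all $h$,
$$\int_{B_\ell}|u(x+h)-u(x)|^2dx\le C\min(|h|,|h|^2)\,\ell^dL^{1/2}.$$
Integrate against $K(h)$, using the trivial bound $C\ell^n$ for $|h|>\ell$. This bounds the double integral in Theorem 3.

Finally, $|\nabla v(x,\lambda)|\le C\int|u(x+h)-u(x)|(\lambda+|h|)^{-n-1}dh$. By Minkowski's inequality, $\int_{B_\ell}|\nabla v(\cdot,\lambda)|^2$ is at most $C\ell^dL^{1/2}/\lambda$ for $\lambda\ge1$, and at most $C\ell^dL^{1/2}\log^2(2/\lambda)$ for $\lambda\le1$. Integration in $\lambda$ proves Theorem 3. ∎

## 2. Decay and barriers

Adding variables preserves stability, so it suffices to prove Theorem 1 for $n=7$. **In §§2–7, $d=6$, $f$ is bistable, $u$ is stable, $|u|\le1$ and $S=\{u=0\}$.** Constants depend only on $f$ unless indicated. This class of solutions is compact in $C^2_{\rm loc}$. One-sided statements also hold with the two phases exchanged.

**Lemma 2.1.** *(a) For each $T$, every ball of radius $C_T$ contains a ball of radius $T$ on which $|u|>3/4$. In particular $\mu(B_C(x))\ge c$ whenever $|u(x)|\le1/2$.*

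*(b) With $\rho=\operatorname{dist}(x,S)$, we have $1-|u(x)|\le C(1+\rho)^{-1}$ and $|\nabla u(x)|\le C(1+\rho)^{-2}$.*

*Proof.* (a) By (1.5), any sequence of balls with radii tending to infinity contains points around which the solutions subconverge to a constant. This constant is stable, so it is $\pm1$. The last assertion follows from the Lipschitz bound and Poincaré's inequality.

(b) A stable solution with $u\ge0$ equals $1$. Indeed, a limit of translates attains $\inf u$, so it is constant because $f\ge0$ on $[0,1]$, and the constant $0$ is unstable. By compactness, $|u|\to1$ uniformly as $\rho\to\infty$.

Suppose $|(-\Delta)^{1/2}w+c(\cdot)w|\le b$ in $B_{\rho/8}(x)$, with $c(\cdot)\ge c>0$. Comparison with a rescaled cutoff plus a constant gives $|w(x)|\le C(b+\|w\|_\infty/\rho)$. If $u(x)>0$ and $\rho$ is large, apply this to $1-u$ and $\partial_iu$ to bound both by $C/\rho$. Then apply it to $w=\partial_i[\chi(2|\cdot-x|/\rho)(1-u)]$, for which $\|w\|_\infty\le C/\rho$ and $b=C/\rho^2$. ∎

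If $S$ is empty, then $u=\pm1$. We assume from now on that it is not.

**Lemma 2.2.** *Let $\ell$ be large and $\tilde u(x)=u(\ell x)$. Let $\psi(0)=0$, $\nabla\psi(0)=0$ and $\|\psi\|_{C^4(B_1^d)}\le\varepsilon\le1$. Suppose $\tilde u(0)=0$ and $\tilde u>0$ in $B_1\cap\{x_n>\psi(x')\}$. Then, for $L^{-2}\le\tau\le1$,*
$$\int_{|x|>\tau}(\tilde u-\operatorname{sgn}x_n)K\le\omega L\,\Delta\psi(0)+C\big(|\Delta\psi(0)|\log L+\varepsilon+L^{-4}\big).\tag{2.1}$$
*In particular,*
$$\Delta\psi(0)\ge-C/L.\tag{2.2}$$

*Proof.* Put $\varepsilon'=\varepsilon+L^{-4}$. Let $b$ be the signed distance, positive above, from the $\ell$-dilate of the graph of $\psi+L^{-4}|x'|^4$. For a small $c$, we have $|D^2b|+\ell|D^3b|\le C\varepsilon'/\ell$ in $B_{4c\ell}$. We may assume $\tau\le c$, because by Lemma 2.1(b) the negative part of the integrand in (2.1) has integral $O(\varepsilon')$ over $c<|x|<1$.

For $x\in B_{c\ell}$, $e=\nabla b(x)$ and $t\in\mathbb R$, we claim that
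$$\begin{aligned}\mathcal J&:=\int_{|z|<\tau\ell}\big[g(t+e\cdot z)-g(t+b(x+z)-b(x))\big]K\,dz\\&=-\frac\omega2\Delta b(x)\int g'(t+h)\log_+\frac{\tau\ell}{|h|}\,dh+O(\varepsilon'/\ell).\end{aligned}\tag{2.3}$$
By the layer-cake formula, $\mathcal J$ is the integral against $g'(t+h)\,dh$ of the signed $K$-volume between $\{e\cdot z=h\}$ and $\{b(x+z)-b(x)=h\}$. The second surface is a graph over $z'\in e^\perp$ of height
$$h-\tfrac12D^2b(x)[z',z']+O\big(\varepsilon'(|z'|+|h|)^3\ell^{-2}\big).$$
The quadratic term, integrated against $(|z'|^2+h^2)^{-(d+2)/2}$, gives the logarithm. The cubic term, the variation of $K$ and the edge of the ball each contribute $O(\varepsilon'/\ell)$. This proves (2.3).

Let $T=L^9$. Let $q$ be a standard cutoff on $\mathbb R$ equal to $0$ for $|t|\le T$ and to $L^5/\ell$ for $|t|\ge2T$. Put $U_s=(g-q)(b-s)$ for $s\ge0$.

We have $u>U_s$ in $B_{4c\ell}\setminus B_{c\ell}$. Indeed, where $b\ge-c'\ell L^{-4}$ with $c'$ small, Lemma 2.1(b) gives $u\ge1-CL^4/\ell>U_s$, and elsewhere $U_s<-1$. Also $U_\ell<-1$ and $U_0(0)=u(0)$. Decreasing $s$, we find $s\ge0$ such that $U_s$ touches $u$ from below at some $x\in B_{c\ell}$.

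Set $t=b(x)-s$, and let $c_n$ be the normalizing constant of $(-\Delta)^{1/2}$. The equations for $u$ and $g$ give
$$\frac{f(g(t)-q(t))-f(g(t))}{c_n}\le\mathcal J+\int_{|z|>\tau\ell}[g(t+e\cdot z)-u(x+z)]K\,dz+\frac{CL^5}{\ell T}.\tag{2.4}$$
The left side is nonnegative, and it is at least $cL^5/\ell$ if $|t|\ge2T$. The right side is at most $CL^2/\ell$. Hence $|t|\le2T$, and $u(x)\le1-c/T$.

By Lemma 2.1(b), $x$ is within $CT$ of $\{u\le0\}$. Since $b(x)\ge-2T$, the quartic term forces $|x|\le\ell^{4/5}$. Thus $\ell\Delta b(x)=-\Delta\psi(0)+O(\ell^{-1/5})$ and $e=e_n+O(\ell^{-1/5})$. The $h$-integral in (2.3) equals $2L+O(\log L)$. Up to an error $O(\ell^{-1/10})$, $\ell$ times the integral in (2.4) is minus the left side of (2.1). This proves (2.1), and $\tau=1$ gives (2.2). ∎

**Lemma 2.3.** *For $y\in S$ and large $t$, $\mu(B_t(y))\ge ct^d\log^{-12}t$. In particular $S$ is unbounded.*

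*Proof.* Suppose first that an open ball of large radius $\rho$ misses $S$ and touches it at $y_0$. Apply (2.1) at $y_0$ with $\ell=c\rho$ and $\tau=L^{-2}$. The negative part of the integrand has integral $O(\log L)$, so
$$\int_{\tau<|x|<2\tau}|\tilde u-\operatorname{sgn}x_n|\le CL\tau^{n+1}=o(\tau^n).$$
Poincaré's inequality gives $\mu(B_\rho(y_0))\ge c\rho^d\log^{-12}\rho$.

Let $\iota(t)=\inf_{y\in S}t^{-d}\mu(B_t(y))$ and fix a small $\vartheta$. Either some point of $B_{t/4}(y)$ is at distance at least $\vartheta t$ from $S$, or $B_t(y)$ contains $c\vartheta^{-n}\ge\vartheta^{-d}$ disjoint balls of radius $\vartheta t$ centred on $S$. Therefore $\iota(t)\ge\min\{c\log^{-12}t,\ \iota(\vartheta t)\}$. Iterate down to a bounded scale and use Lemma 2.1(a).

If $S$ were bounded, Lemma 2.1(b) would give $\mu(B_t)=O(t^{d-1})$, a contradiction. ∎

## 3. Blow-downs and the regularity scale

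Call $x$ *good at scale $\ell$* if $a(x)\le L^{200}\ell^{-2}$ and $\operatorname{dist}(x,S)\le L^{100}$. In any ball of radius $\ell$,
$$\mu(\text{points that are not good})\le C\ell^dL^{-30}.\tag{3.1}$$
For the first condition this follows from (1.5). For the second, use Lemma 2.1(b) and (1.4) with $|J|\le CL^{-100}$ and $s=L^{-64}$.

**Lemma 3.1.** *If $\ell$ is large, $x$ is good and $L^{200}\le\lambda\le\ell L^{-200}$, then*
$$\int_{\mathbb S^d}|u(x+\lambda\xi)-\operatorname{sgn}(\xi\cdot\nu(x))|\,d\xi\le L^{-40}.$$

*Proof.* Let $e=\nu(x)$. By Cauchy–Schwarz and (1.5), for $1\le\lambda\le\ell$,
$$\lambda^{-d}\int_{B_\lambda(x)}\big|\nabla u-|\nabla u|e\big|\le CL^{101}\lambda/\ell.\tag{3.2}$$
The integrand is Lipschitz, so it is at most $\ell^{-c}$ on $B_{L^{300}}(x)$. In that ball, therefore, $u(y')\ge u(y)-o(1)$ whenever $(y'-y)\cdot e\ge0$.

Apply Lemma 2.1(a) on both sides of a zero of $u$ nearest to $x$. We find that $\pm u>0$ in this ball where $\pm(y-x)\cdot e>2L^{100}$. By Lemma 2.1(b), the function $\Phi(\lambda)=\int_{\mathbb S^d}u(x+\lambda\xi)\,\xi\cdot e\,d\xi$ satisfies $\Phi(L^{200})\ge2\omega-CL^{-99}$.

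Moreover, $\Phi'(\lambda)\ge-\int_{\mathbb S^d}|\nabla u-|\nabla u|e|(x+\lambda\xi)\,d\xi$. Summing (3.2) dyadically gives $\Phi\ge2\omega-CL^{-99}$ in the whole range. Since $2\omega-\Phi=\int|u-\operatorname{sgn}(\xi\cdot e)|\,|\xi\cdot e|\,d\xi$, the lemma follows. ∎

**Lemma 3.2.** *If $X\in C^2_c(B_\ell;\mathbb R^n)$ and $|D^2X|\le1/\ell$, then $\big|\int\operatorname{div}_{\nu^\perp}X\,d\mu\big|\le C\ell^dL^{-1/3}$.*

*Proof.* We have $W(u)\le Cf(u)^2+C1_{\{|u|\le1/2\}}$. Plancherel's theorem, after a cutoff, gives $\int_{B_\ell}f(u)^2\le C\int_{B_{3\ell}}|\nabla u|^2+C\ell^{n-2}$. With Lemma 2.1(a) and (1.5), this yields $\int_{B_\ell}W(u)\le C\ell^dL^{1/2}$.

Let $\Gamma(z)=c|z|^{-d}\chi(|z|/\ell)$ be the truncated fundamental solution of $(-\Delta)^{1/2}$, and let $\Psi=\Gamma*\nabla u$. Then $f(u)=-\operatorname{div}\Psi+O(1/\ell)$. Multiply by $X\cdot\nabla u$ and integrate by parts:
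$$\begin{aligned}O(\ell^dL^{1/2})={}&\int\big(\nabla u\cdot DX\,\Psi-\operatorname{div}X\ \Psi\cdot\nabla u\big)\\&-\frac12\iint(X(x)-X(y))\cdot\nabla\Gamma(x-y)\ \nabla u(x)\cdot\nabla u(y).\end{aligned}$$
With $z=x-y$, replace the last kernel by $-d\,\Gamma(z)\,z\cdot DX(x)z/|z|^2$. The difference has $y$-gradient $O(|z|^{-d}/\ell)$ and is supported in $|z|\le\ell$. After integration by parts in $y$, it contributes $O(\mu(B_{2\ell}))$.

All the $y$-integrals now have the form $\int J(z)\chi(|z|/\ell)\nabla u(x-z)\,dz$, with $J$ smooth and homogeneous of degree $-d$. Split this integral with a smooth dyadic partition. The part $|z|\le1$ is $O(1)$. So is each other piece, after integration by parts. The integral is thus always $O(L)$. At a good point, Lemma 3.1 applies to all but $O(\log L)$ pieces, so the integral equals
$$2L\,\nu(x)\int_{\mathbb S^d\cap\nu(x)^\perp}J+O(\log L).$$
At good points the total integrand with respect to $\mu$ is therefore
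$$c'L\big(\nu\cdot DX\nu-\operatorname{div}X+\tfrac12\operatorname{div}_{\nu^\perp}X\big)+O(\log L)=-\tfrac{c'}2L\operatorname{div}_{\nu^\perp}X+O(\log L),$$
with $c'>0$. Now use (3.1) and (1.5), and divide by $L$. ∎

Define the density ratio
$$\Theta(x,t)=\frac{\int\chi(|y-x|/t)\,d\mu(y)}{2t^d\int_{\mathbb R^d}\chi(|y'|)\,dy'}.$$
Lemma 3.2 with $X=\chi(|y-x|/t)(y-x)$, and (1.3), give respectively
$$t\,\partial_t\Theta\ge-C\log^{-1/3}t,\qquad \Theta(x,t)^2\le1+Ct^{2-d}\mathcal A(B_t(x)).\tag{3.3}$$

A *blow-down* is a sequence $\tilde u_j(x)=u_j(x_j+\ell_jx)$, with $u_j$ stable and $\ell_j\to\infty$. We write $S_j,\mu_j,\mathcal A_j$ for the rescaled objects. Let $V_j$ be the varifold with weight $\mu_j/2$ and tangent planes $\nu^\perp$. We pass to subsequences freely.

**Proposition 3.3.** *In any open set where $\mu_j$ is locally bounded, $V_j$ converges to a stationary varifold $V$ with density at least $1$ on its support, and $S_j\to\operatorname{spt}V$ locally. Where $V$ is a smooth hypersurface with constant multiplicity $\vartheta<2$, we have $\vartheta=1$, and $\tilde u_j$ tends to opposite signs on the two sides.*

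*Proof.* Stationarity follows from Lemma 3.2. By Lemma 2.1(b), $\mu_j\to0$ away from $\lim S_j$. By Lemma 2.3 and (3.1), each point of $\lim S_j$ is a limit of good points. At a good point, Lemma 3.1 gives $\Theta\ge1-o(1)$ at the rescaled radius $L_j^{-200}$. Between this radius and any fixed radius, the loss in (3.3) is $O(L_j^{-1/3}\log L_j)\to0$. This proves the first assertion.

For the second, a diagonal blow-up reduces us to the case where $V$ is the hyperplane $P=e^\perp$ with multiplicity $\vartheta$. Then $\int_{B_2}(1-(\nu\cdot e)^2)\,d\mu_j\to0$. By (3.1) and the Besicovitch maximal inequality, every $x\in B_1$ outside a set of mass $o(1)$ has the following properties:

- $x$ is good and $\nu(x)=\pm e+o(1)$;
- the $\mu_j$-average of $1-(\nu\cdot e)^2$ over $B_\rho(x)$ is $o(1)$, uniformly for $\rho\le1$.

Rescale around such points by any $\rho_j\to0$ with $\rho_j\ge L_j^{-200}$. By (3.3), the limit has density ratios at most $\vartheta<2$. It is stationary and its tangent planes are parallel to $P$, so it is a union of parallel hyperplanes, each of multiplicity at least one. Its support contains the origin, so it is $P$.

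Hence, for large $j$, $\tilde u_j$ has no zero in either of the truncated cones
$$\{y:\ \pm(y-x)\cdot e\ge|y-x|/2,\ \ L_j^{-200}\le|y-x|\le1\}.$$
By Lemma 3.1, $\tilde u_j$ is positive in the cone towards which $\nu(x)$ points and negative in the other. Thus the limit of $\tilde u_j$ is, say, $\operatorname{sgn}(e\cdot x)$, and $\nu=e+o(1)$ at all these points. So $e\mu_j$ and $\nabla\tilde u_j\,dx$ have the same limit in $B_1$, which gives $\vartheta=1$. ∎

By Allard's theorem we can fix $\delta\in(0,\frac12)$ with the following property. Any such limit in $B_1$, with $0\in\operatorname{spt}V$ and $\Theta(0,1)\le1+\delta$, is in $B_c$ a smooth minimal graph with bounded curvature. Its multiplicity is one by Proposition 3.3. Hence $\Theta(0,\vartheta_0)\le1+\delta/4$ for a fixed small $\vartheta_0$.

By compactness, for $y\in S$ and large $t$, the bound $\Theta(y,t)\le1+\delta/2$ implies the same bound at radius $\vartheta_0t$. Iterate, and use (3.3) at the intermediate radii. We obtain $r_0\ge3$ such that
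$$y\in S,\ \ \Theta(y,t)\le1+\delta/2\quad\Longrightarrow\quad\Theta(y,t')<1+\delta\ \text{ for }r_0\le t'\le t.\tag{3.4}$$
Define the **regularity scale**
$$r(x)=\inf\{t+|x-y|:\ y\in S,\ t\ge r_0,\ \Theta(y,t)\ge1+\delta\}.$$
Either $r\equiv\infty$, or $r$ is $1$-Lipschitz and $r\ge\max\{r_0,\operatorname{dist}(\cdot,S)\}$. In a blow-down, $r_j$ denotes its rescaling.

**Lemma 3.4.**

*(a) If $t\le r(x)$, then $\mu(B_{t/10}(x))\le Ct^d$. Hence $\mu(B_\rho\cap\{r\ge t\})\le C\rho^n/t$ for every ball of radius $\rho\ge t$.*

*(b) If $t\ge r(x)$, then $\mathcal A(B_{4t}(x))\ge ct^{d-2}$.*

*(c) If a blow-down limit has density one at $z$, then $\liminf r_j(z)>0$.*

*(d) No blow-down centred at zeros $x_j$, with $\ell_j=r(x_j)$, has $\lim S_j$ contained in a hyperplane.*

*Proof.* For (a), use the bound on $\Theta$ if $S$ meets $B_{t/5}(x)$, and Lemma 2.1(b) otherwise. For (b), (3.4) gives $y\in S\cap B_{2t}(x)$ with $\Theta(y,2t)>1+\delta/2$, and (3.3) applies. Part (c) follows from (3.4).

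For (d), suppose $\lim S_j\subset\{x_n=0\}$. We first bound the mass by an argument of White [W]. By (a), $\mu_j(B_{1/10})$ is bounded. Given $\rho$, let $\psi=|x'|^{-d}-\rho^{-d}+Mx_n^2$. For large $M$, the trace of $D^2\psi$ on every hyperplane is positive where $|x'|\ge1/20$.

Let $X$ be the field $\nabla(\psi_+^4)$, cut off inside $\{|x'|\le1/20\}$ and outside a slab around $\{x_n=0\}$ so thin that $X$ has compact support. The regions where the cutoffs vary carry bounded mass. Where the cutoffs equal one, $\operatorname{div}_{\nu^\perp}X\ge c\psi_+^3$. Lemma 3.2 therefore bounds $\mu_j$ on compact subsets of $B_\rho$.

By the constancy theorem, the limit is the hyperplane with multiplicity at most $1+\delta$, hence one. Then (3.4) gives $r_j(0)\to\infty$, whereas $r_j(0)=1$. ∎

## 4. The zero set below the regularity scale

For $y\in S$, let $\beta(y,t)\le1$ be the least $\beta$ for which there is a unit vector $e=e(y,t)$ with $\pm u>0$ in $B_t(y)\cap\{\pm e\cdot(x-y)>\beta t\}$.

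**Lemma 4.1.** *For $t\ge2$, $\beta(y,t)\le C\big((t/r(y))^{1/2}+\log^{-2}t\big)$.*

*Proof.* For $\varepsilon>0$, the supremum over $(y,t)$ of $\beta/((t/r)^{1/2}+\log^{-2}t+\varepsilon)$ is finite. Suppose it tends to infinity along some sequence $(u_j,\varepsilon_j)$. Choose $(y_j,\ell_j)$ attaining at least half of it, and put $\beta_j=\beta(y_j,\ell_j)$. Then $\ell_j\to\infty$, $r(y_j)/\ell_j\to\infty$ and $\beta_j\ge L_j^{-2}$.

Blow down at $y_j$ with scale $\ell_j$, and rotate so that $e(y_j,\ell_j)=e_n$. Allard's curvature bound holds in the limit at arbitrarily large scales. So the limit is a hyperplane separating the two phases, and $\beta_j\to0$.

By the choice of $(y_j,\ell_j)$, the flatness at rescaled radius $\tau$ is at most $3\beta_j\max(1,\tau^{1/2})$. For each fixed $\tau$ and large $j$, this holds locally uniformly in the centre. At the origin it holds for all $\tau\ge1$.

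Divide the $x_n$-coordinate by $\beta_j$, and compare the approximating planes at successive dyadic scales. The stretched zero sets locally oscillate by at most $C\tau\log(2/\tau)$ over balls of radius $\tau<1$. They therefore converge to the graph of a continuous $\phi$, with $|\phi|\le C(1+|x'|^{3/2})$.

Suppose a quadratic polynomial $Q$ touches $\phi$ strictly from above. Then vertical translates of the graph of $\beta_jQ$ touch $S_j$ from above in a ball of fixed radius. Apply (2.1) there with $\tau=1$ and $\varepsilon=O(\beta_j)$. The flatness bounds at large radii and Lemma 2.1(b) show that the left side is $O(\beta_j)$. Dividing by $L_j\beta_j$ gives $\Delta Q\ge0$.

The same argument applies from below. So $\phi$ is harmonic, and hence affine. This gives $\beta(y_j,\ell_j)=o(\beta_j)$, a contradiction. ∎

Summing over dyadic scales, we obtain
$$|e(y,t)-e(y,t')|\le C\big((t'/r(y))^{1/2}+1/\log t\big)\qquad(2\le t\le t').\tag{4.1}$$

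**Lemma 4.2.** *Let $u_j(y_j)=0$ and $r(y_j)\to\infty$, where the value $\infty$ is allowed. Along a subsequence, $u_j(y_j+\cdot)\to g(e_*\cdot x)$, where $e_*=\lim_{t\to\infty}\lim_je(y_j,t)$. In particular, if $r\equiv\infty$, then $u$ is a layer.*

*Proof.* Let $\bar u$ and $\bar S$ be the limits of the solutions and of their zero sets. Lemmas 2.1(b) and 4.1 pass to the limit with $\bar S$ in place of $S$. At each point of $\bar S$, the normal at scale $t$ is within $C/\log t$ of $e_*$.

Fix $e$ with $e\cdot e_*>0$, and $\delta_0>0$ such that $f'(t)<0$ for $|t|\ge1-\delta_0$. We claim that
$$\bar u(x+\tau e)\to1\ \text{ as }\tau\to\infty,\quad\text{uniformly on }\{\bar u\ge-1+\delta_0/2\}.\tag{4.2}$$
Indeed, $\bar u(x-se)\to-1$ as $s\to\infty$. So the backward ray from $x$ contains a point where $\bar u=-1+\delta_0/2$. That point is within distance $C$ of $\bar S$, and flatness around the nearby point of $\bar S$ gives (4.2). Every limit $\hat u$ of translates of $\bar u$ inherits (4.2) on $\{\hat u\ge-1+\delta_0\}$.

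We now use the sliding method. Call $\tau>0$ bad if $\sup(\bar u-\bar u(\cdot+\tau e))>0$. In that case some $\hat u$ attains this supremum at $0$. Then $\hat u(0)>\hat u(\tau e)$ and $f(\hat u(0))\ge f(\hat u(\tau e))$, which forces
$$\hat u(0)\ge-1+\delta_0,\qquad\hat u(\tau e)\le1-\delta_0 .$$
By (4.2), the bad values are bounded. If there are any, let $\tau_*>0$ be their supremum. A further limit gives $\hat u\le\hat u(\cdot+\tau_*e)$, with equality at $0$ and $|\hat u(0)|\le1-\delta_0$. By the strong maximum principle $\hat u$ is periodic in the direction $e$, contrary to (4.2).

Thus $\partial_e\bar u\ge0$ whenever $e\cdot e_*>0$. So $\bar u$ is a monotone function of $e_*\cdot x$ with limits $\pm1$, and it equals $g(e_*\cdot x)$. ∎

**It remains to rule out $r<\infty$, which we now assume.** Unless another scale is specified, we write $L=\log r(x)$. The symbol $o(1)$ denotes a quantity that tends to zero uniformly as $r\to\infty$.

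For a hypersurface with unit normal $N$, second fundamental form $A$ and principal directions $e_i$, our convention is $\partial_iN=-\lambda_ie_i$ and $H=\sum\lambda_i$.

Call a blow-down *parallel* if $r_j(0)=1$ and its limit is a locally finite union of parallel hyperplanes of multiplicity one. The phases then alternate. By Lemma 3.4(c), $r_j$ is locally bounded above and below.

**Lemma 4.3.** *There are a constant $\rho_*$ and a closed set $\Sigma$ with these properties.*

*(a) Each point of $S$ or $\Sigma$ is within $Cr/L$ of the other set.*

*(b) If $x\in\Sigma$ and $r=r(x)\ge\rho_*$, then $\Sigma\cap B_{cr}(x)$ is a smooth graph of small slope, with $|\nabla^iA|\le C_ir^{-1-i}$ and $|\nabla^iH|\le C_ir^{-1-i}/L$.*

*(c) In a parallel blow-down, let $z_j\in\Sigma_j$ converge, and choose either orientation $N$. Let $h\in(0,\infty]$ be the distance to the next plane on the side of $N$. Then $\liminf L_jH(z_j)\ge-2/h$.*

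*Proof.* Fix a small $\sigma_0$. Take $z\in S$ with $r(z)$ large, rescale by $\ell=\sigma_0r(z)$, and set $e_n=e(z,\ell)$. By Lemma 4.2 and (4.1), $S\cap B_{10}$ is the graph of a $C^1$ function $\gamma$ of slope at most $\varepsilon_1=C\sigma_0^{1/2}$.

By Lemma 4.1, $\gamma$ is within $C\varepsilon_1s^{3/2}$ of an affine function on each ball of radius $s\ge L^{-3}$. Its mollification at scale $L^{-3}$ therefore has $C^{1,1/2}$ norm at most $C\varepsilon_1$. Let $\gamma_0$ solve the minimal surface equation in $B_1^d$ with these mollified boundary values. With $t=1-|x'|^2$, Schauder theory for small data gives $|D^i\gamma_0|\le C_i\varepsilon_1t^{1-i}$ for $i\ge1$. We claim that, for a large constant $M$,
$$|\gamma-\gamma_0|\le ML^{-1}t^{3/4}+L^{-2}.\tag{4.3}$$

Suppose that $\gamma-\gamma_0-ML^{-1}t^{3/4}$ has a maximum exceeding $L^{-2}$. Since $|\gamma-\gamma_0|\le L^{-3}+C\varepsilon_1t$, we have $t\ge L^{-2}$ at the maximum point. There, a translate of the graph of $\gamma_0+ML^{-1}t^{3/4}$ touches $S$ from above. Its mean curvature is at most $-(c-C\varepsilon_1)ML^{-1}t^{-5/4}$. But (2.2), at scale $t/10$, bounds the mean curvature below by $-C/(tL)$. This is a contradiction for large $M$. The lower bound is symmetric.

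Let $\Gamma_z$ be the graph of $\gamma_0+(\gamma-\gamma_0)(0)\,t$ over $B_{1/2}^d$. It is within $O(1/L)$ of $S$, and its mean curvature is $O(1/L)$ in every $C^m$. By interior estimates for the difference, two overlapping graphs of this kind differ by $O(1/L)$ in every $C^m$.

Cover $S\cap\{r\ge\rho_*/8\}$ by balls $B_{\sigma_0r(z_i)/100}(z_i)$ with bounded overlap. Average the signed distance functions of the $\Gamma_{z_i}$ with a partition of unity subordinate to the doubled balls and having scale-invariant bounds. In a tube around $S$ of width $cr$, the zero set of this average is a graph that is $O(1/L)$-close in $C^m$ to each nearby $\Gamma_{z_i}$. Let $\Sigma$ be the part of this zero set in $\{r\ge\rho_*/4\}$, together with $S\cap\{r\le\rho_*/2\}$. This gives (a) and (b).

In a parallel blow-down, $\gamma_0\to0$ smoothly in the interior. Let $u_\infty$ be the limit of the solutions in the local coordinates above, and put
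$$h_*=\omega^{-1}\int(u_\infty-\operatorname{sgn}x_n)K .$$
The integrand vanishes near $0$. Apply (2.1), with small fixed $\tau$, to touching graphs $\gamma_0+Q/L+\text{const}$, where $Q$ is quadratic. Here $\varepsilon\to0$. We find that the upper and lower relaxed limits of $L(\gamma-\gamma_0)$ are a subsolution and a supersolution of $\Delta\phi=h_*$. By (4.3) they vanish on the boundary, so both equal $-h_*t/(2d)$.

Thus $\Gamma_z$ is within $o(1/L)$ of $S$, and $LH_{\Gamma_z}\to h_*$ smoothly. Overlapping graphs now differ by $o(1/L)$ in $C^m$, so $LH_\Sigma\to h_*$ too. Finally, $h_*\ge-2\omega^{-1}\int_{x_n>h}K=-2/h$. The other orientation is symmetric. ∎

Orient $\Sigma$ towards the positive phase. Fix $\sigma>0$ so small that, where $r\ge\rho_*$, the nearest-point projection $\pi$ onto $\Sigma$ is smooth within distance $10\sigma r$, and $\Sigma$ is a single graph in balls of that radius.

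Disintegrate $\mu$ along the fibres of $\pi$, with respect to area on $\Sigma$. Lemmas 2.1(b) and 4.2, and (4.1) with $t'=r/\sqrt L$, give the following.

> **(F)** Each fibre has bounded density and mass $2+o(1)$. Its part at distance more than $T$ from $S$ has mass at most $C/T$. For fixed $T$, we have $\nu=N\circ\pi+o(1)$ within distance $T$ of $S$.

Call a pair $(x,y)$ *near* if $|x-y|\le\sigma\min\{r(x),r(y)\}$, and *far* otherwise. Far pairs satisfy $|x-y|\ge c\max\{r(x),r(y)\}$. Split $a=a_{\rm near}+a_{\rm far}$ accordingly. With $r=r(x)$, define
$$\Lambda(x)=r^{2-d}\int\Big(1+\frac{|x-y|}r\Big)^{-100}d\mathcal A(y),\qquad \bar A(x)^2=r^{-d}\int_{\Sigma\cap B_{\sigma r}(x)}|A|^2+(rL)^{-2}.$$
By Lemma 3.4(b), $\Lambda\ge c$. The values of $\Lambda$ in $B_{r/2}(x)$ are comparable. Elliptic estimates for Simons' identity give $r^i|\nabla^iA|\le C_i\bar A(x)$ in $B_{\sigma r/2}(x)$.

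For $z\in\Sigma$ with $r(z)$ large, use coordinates with $z=0$ and $N(z)=e_n$. Put $s=rL^{-1/8}$ and $\phi_z(x)=\varrho_s(x')1_{\{|x_n|<s\}}$, where $\varrho_s$ is a standard radial mollifier on $\mathbb R^d$. Since $s=o(r)$, we have $\int_\Sigma\phi_z(x)\,dz\le1+o(1)$ for each $x$.

**Lemma 4.4.** *We have $L\bar A^2\le C\Lambda r^{-2}$, and*
$$\int\phi_z\,a_{\rm near}\,d\mu\ge(4\omega-o(1))L|A(z)|^2-o(1)\Lambda r^{-2}.$$

*Proof.* Rescale so that $r(z)=1$, keeping the value of $L$. Fix $\varepsilon>0$. By (F), the level sets $\{u=\tau\}$ with $|\tau|\le1-\varepsilon$ are graphs $\gamma_\tau$ of slope $o(1)$ over $B^d_{3s}$. They lie within $C_\varepsilon e^{-L}$ of one another. Let $\bar\gamma$ be their average in $\tau$, convolved with $\varrho_s$. The coarea formula and Jensen's inequality give
$$\int\phi_z\,a_{\rm near}\,d\mu\ge(4-C\varepsilon)\int_{Le^{-L}<|h|<s}\frac{|\nabla\bar\gamma(h)-\nabla\bar\gamma(0)|^2}{|h|^{d+2}}\,dh .$$
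By Lemma 4.3(a), $D^2\bar\gamma=A(z)+O(s\bar A+s^{-2}/L)$ in $B_s^d$. Hence the right side is at least
$$(4\omega-C\varepsilon)L|A(z)|^2-C_\varepsilon\big(L^{3/4}\bar A^2+L^{-1/2}\big).\tag{4.4}$$
Integrating over nearby centres yields
$$L\bar A(z)^2\le C\Lambda(z)+CL^{-1/4}\sup_{\Sigma\cap B_\sigma(z)}L\bar A^2.$$
Iterate four times, and use $\bar A\le C$ and $\Lambda\ge c$. This proves the first assertion. Inserting it into (4.4) proves the second. ∎

## 5. A differential inequality for the two inscribed radii

Let $\theta>0$ be small. Constants without a subscript $\theta$ do not depend on it. For $x\in\Sigma$ with $r(x)$ large, define
$$k_\pm(x)=\max\Big\{\sup_{y\in\Sigma\setminus\{x\}}\frac{\pm2N(x)\cdot(y-x)}{|y-x|^2},\ \ (1+\theta)\max_i(\pm\lambda_i(x))\Big\},$$
$$k=\max\{k_++k_-,\ (1+\theta)k_+,\ (1+\theta)k_-\},\qquad w=\log k.$$
Since $\Sigma$ is unbounded, $k_\pm\ge0$. Moreover,
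$$c/r\le k\le C/r,\qquad|\nabla k|\le C/r^2,\qquad\nabla^2k\ge-C/r^3.\tag{5.1}$$
The lower bound for $k$ follows from Lemmas 3.4(d) and 4.3(a). The other bounds hold, also for $k_\pm$, because these functions are locally suprema of functions with scale-invariant $C^2$ bounds. To see this for $y$ close to $x$, write $y'=x'+h$ in a graph chart and hold $h$ fixed.

**Proposition 5.1.** *Where $r$ is large, depending on $\theta$, the inequality*
$$\Delta w\ge(1-C\sqrt\theta)|\nabla w|^2-|A|^2-C\sqrt\theta\,\bar A^2-E\tag{5.2}$$
*holds on $\Sigma$ in the sense of distributions, with a function $E\ge0$ such that*
$$\int_{\Sigma\cap B_{\sigma r}(x)}LE\le C_\theta\,r^{d-2}\Lambda(x)^{1/2}.\tag{5.3}$$
*In a parallel blow-down, locally uniformly,*
$$L_jE\le(1+\theta)\frac{k_+^3+k_-^3}k+o(1).\tag{5.4}$$

*Proof.* By semiconvexity, the singular part of $\Delta w$ is nonnegative. It therefore suffices to work at points $x$ where $k$ and $k_\pm$ are twice differentiable. We set $E=0$ at all other points. Rescale so that $r(x)=1$.

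Choose one expression attaining the maximum that defines $k(x)$, and call the signs occurring in it *active*. An active sign satisfies $k_\pm\ge c\theta$. We treat the sign $+$; for the other sign, reverse $N$. Put $b=\nabla w(x)$.

*Step 1: the case $k_+>(1+\theta)\max\lambda_i$.* The supremum is then attained at a *contact point* $y\ne x$. We have $|y-x|\le C_\theta$ and $k_+-\lambda_i\ge c\theta^2$. Assume for now that $r(y)\ge1/L$, so that $\Sigma$ is smooth at $y$.

Put $z=y-x$. The function $Z=\frac12k_+(x)|y-x|^2-N(x)\cdot(y-x)$ has a minimum, equal to zero, at $(x,y)$. Reflection across $z^\perp$ takes $N$ to $N'=N-k_+z$, which is normal to $\Sigma$ at $y$. It takes the $e_i$ to a tangent frame at $y$. Let $H'$ be the mean curvature at $y$ with respect to $N'$. In these frames, the first-order condition is $\partial_ik_+=2(k_+-\lambda_i)z_i/|z|^2$, and
$$\Delta_xZ=\tfrac12|z|^2(\Delta k_++|A|^2k_+-Hk_+^2)-2\nabla k_+\cdot z+dk_++\nabla H\cdot z-H,$$
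$$\Delta_yZ=dk_+-H',\qquad\partial_{x_i}\partial_{y_i}Z=-(k_+-\lambda_i).$$
Since $\sum_i(\partial_{x_i}+\partial_{y_i})^2Z\ge0$, we obtain Brendle's inequality
$$\Delta k_++|A|^2k_+\ge\sum_i\frac{2(\partial_ik_+)^2}{k_+-\lambda_i}-\mathcal R_+,\qquad \mathcal R_+=-Hk_+^2-\frac2{|z|^2}(H'-H-\nabla H\cdot z).\tag{5.5}$$
Lemma 4.3(b), with Taylor's formula when $|z|\le\sigma$, gives $|\mathcal R_+|\le C_\theta/(L\min\{1,r(y)\})$. Completing squares shows that
$$\Delta k_++|A|^2k_+\ge4b\cdot\nabla k_+-2(1+\theta)\sum_ib_i^2(k_+-\lambda_i)-C\sqrt\theta\,|b|\bar A-\mathcal R_+.\tag{5.6}$$

*Step 2: the case $k_+=(1+\theta)\lambda_1$, where $\lambda_1=\max\lambda_i$.* We show that (5.6) holds with $\mathcal R_+=O(1/L)$.

Along the normal section in direction $e_1$, the quotient defining $k_+$ equals $\lambda_1+\frac13s\nabla_1A_{11}+O(\bar As^2)$. It is at most $(1+\theta)\lambda_1$. Taking $s=\pm c\sqrt\theta$ gives $|\nabla_1A_{11}|\le C\sqrt\theta\bar A$.

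Extend $e_1$ to a unit tangent field $e$ with $\nabla_1e=\sum_{i>1}b_ie_i$ and $\nabla_ie=0$ for $i>1$, at $x$. Then $(1+\theta)A(e,e)$ touches $k_+$ from below. In particular $\partial_ik_+=(1+\theta)\nabla_iA_{11}$. The identities of Simons and Codazzi give
$$\Delta(A(e,e))=-|A|^2\lambda_1+4\sum_{i>1}b_i\nabla_iA_{11}-2\sum_{i>1}b_i^2(\lambda_1-\lambda_i)+O(1/L).$$
Multiply by $1+\theta$. The missing term $4b_1\partial_1k_+$ is $O(\sqrt\theta|b|\bar A)$, so (5.6) follows.

*Step 3: adding the two sides.* If both signs are active, add their inequalities and use $(k_+-\lambda_i)+(k_-+\lambda_i)=k$. If only one is active, multiply its inequality by $1+\theta$ and use $k_\pm\mp\lambda_i\le k_++k_-\le k$. In both cases the gradient terms total at least $(2-C\theta)k|b|^2$. Since $\Delta w=\Delta k/k-|b|^2$, this gives (5.2) with error at most $(1+\theta)k^{-1}\sum_{\rm active}\max\{\mathcal R_\pm,0\}$.

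Define $E$ as the least nonnegative error for which (5.2) holds at $x$. By (5.1), $E\le C$ always, even if a contact point has $r(y)<1/L$. Hence
$$LE\le C_\theta\min\{L,1/r_*\},\tag{5.7}$$
where $r_*(x)$ is the minimum of $r$ over $x$ and the contact points used.

In a parallel blow-down $A\to0$, so every active sign falls under Step 1. For the sign $+$, we have $z\to hN$ and $k_+\to2/h$, where $h$ is the gap to the next plane. Both $N$ and $N'$ point into this gap. By Lemma 4.3(c),
$$L_j\mathcal R_+=-\tfrac12k_+^2L_j(H+H')+o(1)\le k_+^3+o(1).$$
This proves (5.4).

*Step 4: contact points do not concentrate.* Let $1/L\le t\le c_\theta$. Let $x_1,x_2\in B_\sigma(x)$ fall under Step 1 for the same sign, with $|x_1-x_2|\le c_\theta$. Suppose their contact points satisfy $r(y_i)\le t$ and $|y_1-y_2|\le16t$. We claim that
$$|x_1-x_2|\le C_\theta t.\tag{5.8}$$
Write $\kappa_i=k_+(x_i)$ and $N_i'=N(x_i)-\kappa_i(y_i-x_i)$. The polynomials
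$$P_i(\xi)=\tfrac12\kappa_i|\xi-x_i|^2-N(x_i)\cdot(\xi-x_i)=\tfrac12\kappa_i|\xi-y_i|^2-N_i'\cdot(\xi-y_i)$$
are nonnegative on $\Sigma$. The number $\alpha=|N_1'-N_2'|$ is small if $c_\theta$ is small.

We first show that $\alpha\le C_\theta t$. Suppose instead that $\alpha/t\to\infty$ along a sequence. In $B_{100t}(y_1)$, the sets $S$ and $\Sigma$ are within $Ct/L\le Ct^2$ of each other. Rescale by $t$ around a zero of $u$ nearest to $y_1$, and take $N_1'=e_n$. The rescaled solution then has one sign, say positive, in
$$B_{50}\cap\{x_n>\min(0,l(x'))+Ct\}.$$
Here $l$ is affine, $|\nabla l|\ge c\alpha$, and $l\le Ct$ at some point of $B^d_{17}$.

Choose $\varepsilon\to0$ with $t\ll\varepsilon\ll\alpha$. Let $\gamma(x')$ be the upper envelope of the nonpositive phase in $B_{30}^d\times[-1,1]$. Let $\phi$ be the upper relaxed limit of $\max\{\gamma/\varepsilon,-1\}$. Since $\varepsilon L\to\infty$, (2.2) shows that $\phi$ is subharmonic. But $\phi\le0$, $\phi(0)=0$, and $\phi=-1$ on an open set. This contradicts the strong maximum principle.

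It follows that $P_2-P_1=\frac12(\kappa_2-\kappa_1)|\xi-y_1|^2+O_\theta(t)$ in $C^1$ on bounded sets. We have $(P_2-P_1)(x_1)\ge0\ge(P_2-P_1)(x_2)$. Also $|x_i-y_1|\ge1/2$, because $r$ is $1$-Lipschitz. Hence $|\kappa_2-\kappa_1|\le C_\theta t$. Using $k_+-\lambda_i\ge c\theta^2$, we conclude that
$$c_\theta|x_1-x_2|^2\le P_1(x_2)+P_2(x_1)=(P_2-P_1)(x_1)-(P_2-P_1)(x_2)\le C_\theta t|x_1-x_2|.$$
This proves (5.8).

By Lemma 3.4(b), the set $\{r\le t\}\cap B_{C_\theta}(x)$ is covered by $C_\theta\Lambda t^{2-d}$ balls of radius $8t$. Thus (5.8) gives
$$\mathcal H^d(\Sigma\cap B_\sigma(x)\cap\{r_*\le t\})\le C_\theta\min\{1,\Lambda t^2\}\qquad(t\ge1/L).$$
Integrating (5.7) with this bound proves (5.3). ∎

## 6. The interaction of parallel sheets

Extend $k$ to $\mathbb R^n$ as follows. Where $r$ is large, set $k=k\circ\pi$ within distance $5\sigma r$ of $\Sigma$. Interpolate with $1/r$ elsewhere, so that $k\asymp1/r$ and $|\nabla k|\le C/r^2$ everywhere. For $2\le p\le3$, define
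$$D(x)=2\int_{(x,y)\text{ far}}\Big(1-\frac{k(y)^p}{k(x)^p}\Big)_+^2K(x-y)\,d\mu(y).$$
Only points with $r(y)\ge cr(x)$ contribute. By Lemma 3.4(a), $D\le Cr^{-2}$, and the part with $|x-y|>Mr$ is at most $C/(Mr^2)$.

**Proposition 6.1.** *There are $p>2$ with $p^2<0.81(1+2p)$, and $c_1\in(0,0.1)$, such that the following holds for all small $\theta$. Given $\Lambda_*$ and $T$, if $r(x)$ is sufficiently large, $\operatorname{dist}(x,S)\le T$ and $\Lambda(\pi x)\le\Lambda_*$, then*
$$1.68\,\omega LE(\pi x)+(1+c_1)D(x)\le(1-c_1)\,a_{\rm far}(x).$$

*Proof.* Take any sequence of such points with $r\to\infty$, and blow down at scale $r$. Then $\mathcal A_j$ is locally bounded, and so is $\mu_j$ by (3.3).

*The blow-down is parallel.* Let $Y$ be the zero set of $\lim r_j$. By Lemma 3.4(b), $Y$ has locally finite $\mathcal H^{d-2}$ measure. Outside $Y$, the limit is a smooth embedded hypersurface of multiplicity one. It is totally geodesic by Lemma 4.4.

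A closed $\mathcal H^{d-1}$-null set does not disconnect a hyperplane, so each planar piece extends to a whole hyperplane in the support. Two such hyperplanes cannot meet, since their intersection would lie in $Y$. The mass bound makes the family locally finite. By monotonicity, $Y$ carries no mass. This proves the claim.

*The limiting inequality.* On each plane, $k$ and $k_\pm$ tend to constants, and $k_\pm$ tends to twice the inverse of the corresponding gap. From now on $k,k_\pm$ denote their values on the plane through the origin. That plane contributes nothing to the limit of $D$.

Let $d_1<d_2<\cdots$ be the distances to the planes on the side of $N$. Let $k^{(i)}$ be the value of $k$ on the $i$-th plane, and put $s_i=\min\{1,k^{(i)}/k\}^p$. The orientations alternate. By (F) and the tail bound for $D$, this side contributes to $\liminf(a_{\rm far}-D)$ at least
$$2\omega\sum_i\frac{4\cdot1_{\{i\text{ odd}\}}-2(1-s_i)^2}{d_i^2}.$$
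Each pair of terms $(2m-1,2m)$ has nonnegative sum, and an unpaired last term is positive. We keep only the terms $i=1,2$.

Put $\alpha=k_+/k\in[0,1]$, where $k_+=2/d_1$. Since $k^{(1)}\ge k_+$, we have $s_1\ge\alpha^p$. If $d_2-d_1\le\alpha d_1=2/k$, then $k^{(2)}\ge k$ and $s_2=1$. Otherwise $d_2\ge(1+\alpha)d_1$. In every case, including when planes are absent, the contribution is at least $\omega k_+^2m_p(\alpha)$, where
$$m_p(\alpha)=2-(1-\alpha^p)^2-(1+\alpha)^{-2}.$$
A direct calculation gives
$$\frac{m_2(\alpha)}\alpha-\frac74=(1-\alpha)\Big[\frac{5+3\alpha}{4(1+\alpha)^2}-1+\alpha+\alpha^2\Big]\ge0,$$
because the fraction in the bracket is at least $1/(1+\alpha)\ge1-\alpha$. The function $m_p(\alpha)/\alpha$ extends continuously to $[2,3]\times[0,1]$. We can therefore fix $p>2$ so close to $2$ that $m_p(\alpha)\ge1.7\alpha$ and $p^2<0.81(1+2p)$.

Put $B=(k_+^3+k_-^3)/k$, so that $B\ge c$ by (5.1). Adding the two sides gives
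$$\liminf(a_{\rm far}-D)\ge1.7\,\omega B .$$
For small $\theta$, (5.4) gives $\limsup1.68\,\omega LE\le1.69\,\omega B$. Since $D\le C$, the asserted inequality holds strictly in the limit, for a small $c_1$ independent of $\theta$. The sequence was arbitrary, so the proposition follows. ∎

## 7. Proof of Theorem 1

We derive a contradiction from $r<\infty$. Choose the parameters in this order: $\theta$ and $\varepsilon$ small, then $\Lambda_*$ and $T$ large, then $\rho_1$ large, then $\rho_0\gg\rho_1$. Finally let $R\to\infty$, with $R\ge r(0)$. Put
$$R_x=R+|x|\ge r(x),\qquad\eta=(R/R_x)^{d/2},\qquad F=\min\{k,1/\rho_0\}^p,$$
$$\zeta=F\eta,\qquad\varphi=\min\{1,r/\rho_0\}^{1/2},\qquad\mathcal M=\int\zeta^2d\mathcal A .$$
By (1.5), $\mathcal M$ is finite. It is positive by Lemma 3.4(b), and it increases with $R$. We will show that $\mathcal M\to0$.

**Step 1: summing errors.** Suppose a measure $\mathfrak m$ satisfies $\mathfrak m(B_{\sigma r(x)}(x))\le\kappa\,r(x)^d$ for all $x$. Then
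$$\int\zeta^2\varphi\,\Lambda r^{-2}\,d\mathfrak m\le C\kappa\,\mathcal M.\tag{7.1}$$
To prove this, insert the definition of $\Lambda$, fix $y$, and integrate first over $\{x:t\le r(x)<2t\}$, for dyadic $t$. This set has measure at most $C\kappa\rho^n/t$ in balls of radius $\rho\ge t$. On it, $|x-y|\ge r(y)-2t$ and $\eta(x)^2\le(1+|x-y|/t)^d\eta(y)^2$. The integral is therefore at most
$$C\kappa\,\eta(y)^2\max\{t,\rho_0\}^{-2p}\min\{1,t/\rho_0\}^{1/2}\min\{1,t/r(y)\}^{50}.$$
The sum over $t$ is at most $C\kappa\zeta(y)^2$, which proves (7.1). The same calculation shows that the region $\{r\le3\rho_1\}$ contributes at most $C\kappa(\rho_1/\rho_0)^{1/2}\mathcal M$. Both $\mu$ and area on the smooth part of $\Sigma$ are admissible, with $\kappa=C$.

Next put $\mathcal T=\int\zeta^2R_x^{-2}\log^2R_x\,d\mu$. Since $p>2$ and $d=6$, we can fix $\gamma<1$ with $2+2p\gamma>d$. **This is where the dimension matters.** Where $r\le R_x^\gamma$, the integrand is $o(1)\zeta^2\varphi r^{-2}$ as $R\to\infty$. Elsewhere it is at most $CR_x^{-2-2p\gamma}\log^2R_x$. By (7.1) and (1.5),
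$$\mathcal T=o(1)(1+\mathcal M)\qquad\text{as }R\to\infty.\tag{7.2}$$
Below, $\mathrm{Err}$ denotes any quantity bounded by $C(\sqrt\theta+\varepsilon)\mathcal M+C_\varepsilon\mathcal T$, with $C$ independent of all the parameters.

**Step 2: stability.** Write $\eta_*=\min\{\eta,\eta'\}$. Then
$$(\zeta-\zeta')^2\le(1+\varepsilon)\eta_*^2(F-F')^2+C_\varepsilon(F^2+F'^2)(\eta-\eta')^2 .$$
The same upper bound holds for the compactly supported functions $F(\eta-s)_+$, $s>0$. We may therefore use it in (1.1) and let $s\downarrow0$. By (1.5),
$$\int(\eta-\eta')^2K\,d\mu(y)\le C\eta(x)^2R_x^{-2}\log^2R_x.$$
Hence
$$\mathcal M\le(1+\varepsilon)\iint\eta_*^2(F-F')^2K\,d\mu\,d\mu+C_\varepsilon\mathcal T.$$

By symmetry, far pairs contribute at most $\int\zeta^2D_0\,d\mu$ to this double integral, where
$$D_0(x)=2\int_{\rm far}(1-F'/F)_+^2K\,d\mu(y)\le\min\{D,\ C\varphi^4r^{-2}\}.$$
The second bound follows from Lemma 3.4(a), because $F(y)<F(x)$ forces $r(y)\ge c\max\{r(x),\rho_0\}$.

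Near pairs contribute only where $r\ge c\rho_0$. If one point of the pair is more than $2\sigma r$ from $\Sigma$, then $|\nabla u|\le Cr^{-2}$ at both. Such pairs contribute at most $C\int_{\{r\ge c\rho_0\}}\zeta^2r^{-3}d\mu\le\varepsilon\mathcal M$.

For the remaining near pairs, $F=F\circ\pi$, and we integrate along the fibres. By (F), the resulting kernel on $\Sigma\times\Sigma$ is at most
$$C\eta(z)^2\min\{|z-z'|^{-d-1},|z-z'|^{-d-2}\}.$$
For $1\le|z-z'|\le r/L$, it is at most $(4+o(1))\eta(z)^2|z-z'|^{-d-2}$. Here we use that $\pi$ is $(1+o(1))$-Lipschitz within distance $o(r)$ of $\Sigma$.

Now pass to geodesic polar coordinates and apply Cauchy–Schwarz along geodesics. Use the invariance of Liouville measure and the identity $\int_{\mathbb S^{d-1}}(\xi\cdot\nabla F)^2d\xi=\omega|\nabla F|^2$. Distances in $[1,r/L]$ give the weight $(4\omega+o(1))L$ in front of $\eta^2|\nabla F|^2$. The other distances give $O(\log L)$. Thus, with
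$$I=\int_{\Sigma\cap\{k<1/\rho_0\}}\log(1/k)\,\zeta^2|\nabla w|^2,$$
we have
$$\mathcal M\le(1+C\varepsilon)\,4\omega p^2I+(1+\varepsilon)\int\zeta^2D_0\,d\mu+\mathrm{Err}.\tag{7.3}$$

**Step 3: the differential inequality.** Let $\chi_1$ be a cutoff equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$. Test (5.2) with
$$G=\chi_1(r/\rho_1)\,\log(1/k)\,\zeta^2\min\{1,(k\rho_0)^{-1/2}\}.$$
Note that $G\le(1+\varepsilon)L\zeta^2$ and $G\le CL\zeta^2\varphi$.

The logarithmic derivative of $G$ with respect to $w$ is $2p+O(1/L)$ where $k<1/\rho_0$. It is $-\frac12+O(1/L)$ where $k>1/\rho_0$. In the latter region the total coefficient of $G|\nabla w|^2$ is still positive, and we discard that term. The other terms are estimated as follows.

- Differentiating $\chi_1$ costs at most $C(\log\rho_1)(\rho_1/\rho_0)^{1/2}\mathcal M\le\varepsilon\mathcal M$.
- Differentiating $\eta$ costs at most $C\int_\Sigma L\zeta^2\varphi/(rR_x)\le\mathrm{Err}$, by Young's inequality and (7.1). The convergence of this integral also allows a cutoff at infinity to be removed.
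- By Lemma 4.4 and (7.1), $\sqrt\theta\int_\Sigma G\bar A^2\le C\sqrt\theta\,\mathcal M$.

We obtain
$$(1+2p-C\sqrt\theta-\varepsilon)\,I\le\int_\Sigma G(|A|^2+E)+\mathrm{Err}.$$
Since $p^2<0.81(1+2p)$, inserting this into (7.3) gives
$$\mathcal M\le0.82\cdot4\omega\int_\Sigma G(|A|^2+E)+(1+c_1)\int\zeta^2D_0\,d\mu+\mathrm{Err}.\tag{7.4}$$

**Step 4: absorption.** Multiply the second inequality of Lemma 4.4 by $G(z)/L$ and integrate over $\Sigma$. On the support of $\phi_z$, the function $\zeta$ varies by a factor $1+o(1)$. With (7.1), this gives
$$0.82\cdot4\omega\int_\Sigma G|A|^2\le0.9\int\zeta^2a_{\rm near}\,d\mu+\mathrm{Err}.$$

We next discard parts of the other two terms of (7.4).

- The part of $\int_\Sigma GE$ where $\Lambda>\Lambda_*$ is at most $C_\theta\Lambda_*^{-1/2}\mathcal M$. This follows from (5.3) and from (7.1), applied to the measure $\Lambda^{-1}r^2LE\,\mathcal H^d$ on that part of $\Sigma$.
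- By (7.1), (F) and Lemma 2.1(b), the parts of $\int\zeta^2D_0\,d\mu$ where $r\le\rho_1$, where $\operatorname{dist}(x,S)>T$, or where $\Lambda(\pi x)>\Lambda_*$ total at most
$$C\big((\rho_1/\rho_0)^{3/2}+T^{-1}+\rho_1^{-1}+\Lambda_*^{-1}\big)\mathcal M .$$

By the order of choices, both bounds are at most $\varepsilon\mathcal M$.

On what remains, Proposition 6.1 applies. By (F), each fibre has mass at least $1.99$ within distance $T$ of $S$. Since $0.82\cdot4<1.68\cdot1.99$, we get
$$0.82\cdot4\omega\int_\Sigma GE+(1+c_1)\int\zeta^2D_0\,d\mu\le(1-c_1)\int\zeta^2a_{\rm far}\,d\mu+\mathrm{Err}.$$

Therefore (7.4) becomes $\mathcal M\le(1-c_1)\mathcal M+\mathrm{Err}$. For small $\theta$ and $\varepsilon$, this gives $\mathcal M\le C_\varepsilon\mathcal T$. By (7.2), $\mathcal M\to0$ as $R\to\infty$, which is the desired contradiction.

Hence $r\equiv\infty$, and $u$ is a layer by Lemma 4.2. ∎

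## 8. Proof of Theorem 2

We follow the reduction of Jerison and Monneau [JM], using these published results.

1. If $\partial_nu>0$, the limits $\underline u,\overline u$ as $x_n\to\mp\infty$ are stable solutions in $\mathbb R^{n-1}$ [CC, proof of Lemma 5.1; FS]. Also, $u$ minimizes the extension energy among competitors lying between the extensions of $\underline u$ and $\overline u$ [CC, Proposition 5.3].
2. A minimizer whose zero set is asymptotically flat along a sequence of radii is one-dimensional. So is a solution with $\partial_nu>0$ and limits $\pm1$, if $n\le8$ [Sa, Theorems 1.1 and 1.3].
3. Blow-downs of a minimizer around a zero subconverge to $1_\Omega-1_{\Omega^c}$, where $\Omega$ minimizes perimeter and $0\in\partial\Omega$. The zero sets converge locally uniformly to $\partial\Omega$ [SV].

By (1) and Theorem 1, each of $\underline u<\overline u$ is $\pm1$ or a layer. If both are constant, (2) applies. Otherwise assume that $\overline u$ is a layer; the other case is symmetric.

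Both limits are minimizers. The extension energy satisfies
$$\mathcal E(\min\{v_1,v_2\})+\mathcal E(\max\{v_1,v_2\})=\mathcal E(v_1)+\mathcal E(v_2).$$
Hence truncating a competitor between the extensions of the two limits does not increase its energy. By (1), $u$ is a minimizer.

Since $u<\overline u$, the set $\{u>0\}$ lies in a half-space. The set $\Omega$ in (3) therefore lies in a half-space whose boundary contains $0\in\partial\Omega$. A perimeter minimizer with this property is that half-space [G, Chapter 17]. So the zero set of $u$ is asymptotically flat, and $u$ is one-dimensional by (2).

In every case $u$ is one-dimensional, nonconstant and stable, so it is a layer. ∎

## References

[A] B. Andrews, *Noncollapsing in mean-convex mean curvature flow*, Geom. Topol. 16 (2012).

[B] S. Brendle, *A sharp bound for the inscribed radius under mean curvature flow*, Invent. Math. 202 (2015).

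[CC] X. Cabré, E. Cinti, *Energy estimates and 1-D symmetry for nonlinear equations involving the half-Laplacian*, arXiv:1004.2866.

[CDSV] H. Chan, S. Dipierro, J. Serra, E. Valdinoci, *Nonlocal approximation of minimal surfaces: optimal estimates from stability*, arXiv:2308.06328.

[CFFFS] H. Chan, X. Fernández-Real, A. Figalli, E. Florit-Simon, J. Serra, *Stable solutions of the Allen–Cahn equation in dimension three are one-dimensional*, arXiv:2609.30194.

[CS] X. Cabré, J. Solà-Morales, *Layer solutions in a half-space for boundary reactions*, Comm. Pure Appl. Math. 58 (2005).

[CSV] E. Cinti, J. Serra, E. Valdinoci, *Quantitative flatness results and BV-estimates for stable nonlocal minimal surfaces*, arXiv:1602.00540.

[DPW] J. Dávila, M. del Pino, J. Wei, *Nonlocal s-minimal surfaces and Lawson cones*, J. Differential Geom. 109 (2018).

[DSTV] S. Dipierro, J. Serra, R. Tsiamis, E. Valdinoci, *Stable s-minimal hypersurfaces in dimensions seven and eight*, arXiv:2611.17249.

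[FS] A. Figalli, J. Serra, *On stable solutions for boundary reactions: a De Giorgi-type result in dimension 4+1*, Invent. Math. 219 (2020).

[G] E. Giusti, *Minimal Surfaces and Functions of Bounded Variation*, Birkhäuser, 1984.

[JM] D. Jerison, R. Monneau, *Towards a counter-example to a conjecture of De Giorgi in high dimensions*, Ann. Mat. Pura Appl. 183 (2004).

[LLW] Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei, K. Wu, *Stable De Giorgi conjecture of the Allen–Cahn equation in $\mathbb R^3$*, arXiv:2609.21680.

[O] OpenAI, *A positive resolution of De Giorgi's conjecture in dimension eight*, preprint (2026), github.com/openai/math.

[Sa] O. Savin, *Rigidity of minimizers in nonlocal phase transitions II*, Anal. Theory Appl. 35 (2019).

[Si] L. Simon, *Lectures on Geometric Measure Theory*, Australian National University, 1983.

[SSY] R. Schoen, L. Simon, S.-T. Yau, *Curvature estimates for minimal hypersurfaces*, Acta Math. 134 (1975).

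[SV] O. Savin, E. Valdinoci, *Γ-convergence for nonlocal phase transitions*, Ann. Inst. H. Poincaré C 29 (2012); *Density estimates for a variational model driven by the Gagliardo norm*, J. Math. Pures Appl. 101 (2014).

[W] B. White, *Controlling area blow-up in minimal or bounded mean curvature varieties*, J. Differential Geom. 102 (2016).
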